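# Gap Scaling of Antiferromagnetic Spin Chains in a Tilted Optical Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Mott insulator in a tilted optical lattice simulates a quantum Ising chain, and a slow increase of the tilt turns it from a paramagnet into an antiferromagnet. The length of chain that can be ordered adiabatically depends on the smallest energy gap met on the way. The chain is not exactly solvable, and the scaling of this gap has been inferred from finite systems and universality arguments. Here we prove that on an even ring of $N$ spins, the third energy level lies at least $N^{-1-o(1)}$ above the ground state at every tilt. The bound holds for the constrained (PXP) chain and for the antiferromagnetic Ising chain in any longitudinal and nonzero transverse field. For the constrained chain we also prove that this gap falls to $O(\ln N/N)$ at some tilt. The minimum gap therefore closes with exponent exactly one. The proof combines the planarity of the path integral with analytic continuation in the length of the ring, and needs no numerical input.

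---

Simon *et al.* [1] realized a proposal of Sachdev, Sengupta and Girvin [2] in which doublon-hole pairs of a tilted Mott insulator act as Ising spins. They ramped a six-site chain into an antiferromagnet and found domains of about five sites. Extending this to long chains requires control of the gap along the ramp. They expected the gap to close as in the Ising universality class, inversely with the length.

Much evidence now supports that expectation. Ramps have been performed in lattice chains of controlled length [3]. Rydberg arrays realize the same constraint with tens of atoms [4], and show the Kibble–Zurek scaling and conformal spectra of an Ising transition [5]. Numerical studies agree [2,6].

Rigorous methods have stopped short of the transition. The chain is solvable without a longitudinal field [7], far from the experimental regime, and perturbation theory works deep inside the phases [8]. Gap methods for frustration-free models do not apply, and such models have dynamical exponent $z\ge2$ when gapless [9]. The recent proof of the Haldane gap and its extensions [10] derive a uniform gap from a finite-size certificate, which cannot exist where the gap closes.

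In this work we determine the exponent of the minimum gap, with a lower bound that is uniform across the whole phase diagram. We take from Ref. [10] the comparison of doubling the length with doubling the inverse temperature, through a spatial transfer matrix [11]. Our planar estimates adapt cluster swapping [12] and symmetric-domain crossing arguments [13]. The bound we obtain on the free energy is an approximate lattice analogue of the monotonicity of entropy over temperature in relativistic theories [14], but it assumes no Lorentz symmetry.

### The Spin Model and Its Gap

Let $n_j\in\{0,1\}$ count the doublon-hole pairs on link $j$, and let $X_j$ flip $n_j$. On a ring of even length $N\ge4$ the Hamiltonian is

$$H_N=-\Omega\sum_jX_j-\Delta\sum_jn_j+J\sum_jn_jn_{j+1}.\tag{1}$$

Here $\Omega=\sqrt2\,t>0$ is set by the tunneling $t$, and $\Delta=E-U$ is the tilt minus the onsite interaction. For finite $J>0$ this is the Ising chain of Ref. [1], with $(h_z,h_x)=(1-\Delta/J,\,2\Omega/J)$. By $J=\infty$ we mean the PXP chain, in which adjacent pairs are forbidden and each $X_j$ is projected onto the allowed states.

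Write $E_0<E_1\le E_2\le\dots$ for the levels, counted with multiplicity. The ground state is unique by the Perron–Frobenius theorem. In the antiferromagnet $E_1$ merges with $E_0$, so the relevant gap is

$$\Gamma_N=E_2-E_0 .$$

**Theorem.** *There is an absolute constant $C$ with the following properties.*

*(a) For each $J/\Omega\in[0,\infty]$ there is an $N_0$ such that, for all even $N\ge N_0$ and all real $\Delta$,*

$$\Gamma_N\ \ge\ \Omega\,N^{-1-C/\ln\ln N}.$$

*The same bound holds for the gap in the translation-invariant sector, in which a uniform ramp evolves.*

*(b) For $J=\infty$ and all large even $N$,*

$$\inf_\Delta\Gamma_N\ \le\ C\,\Omega\,\frac{\ln N}{N}.$$

For the constrained chain, therefore, $\inf_\Delta\Gamma_N=\Omega N^{-1+o(1)}$. In this sense $z=1$.

We set $\Omega=1$ from here on. Part (a) follows below from three lemmas, which are proved in the Methods. Part (b) is proved in the Supplementary Information (SI). The letters $c,C$ denote positive absolute constants that may change between occurrences.

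### Two Readings of the Partition Function

Subtract from $H_x$ the infinite-chain ground energy per site times $x$. For even $x\ge4$ define

$$Z(x,\beta)=\operatorname{Tr}e^{-\beta H_x},\qquad p(\beta)=\lim_{x\to\infty}\frac1x\ln Z(x,\beta).$$

The pressure $p$ is nonincreasing and lies in $[0,\ln2]$. Read in the time direction, $Z$ is a sum over energy levels. Read in the space direction, it is a sum over eigenvalues of a symmetric transfer matrix. This gives (see Methods)

$$Z(x,\beta)=\int\lambda^{x-4}\,d\nu_\beta(\lambda),\qquad Z(x,\beta)\ge e^{xp(\beta)},\qquad E_0(x)\le0,\tag{2}$$

where $\nu_\beta$ is a finite positive measure on $[0,e^{p(\beta)}]$.

The path integral is a planar model with two spin values. This forces one of the two readings to be dominated by its leading term.

**Lemma 1.** *For all even $x\ge4$ and all $\beta>0$,*

$$Z(x,\beta)\le\tfrac73\max\{e^{xp(\beta)},\,e^{-\beta E_0(x)}\}.$$

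It is essential that $7/3<3$. Three nearly degenerate levels then force a nonzero pressure. The second lemma says that the spatial reading takes over once the ring is longer than $1/p$.

**Lemma 2.** *There is an absolute constant $A\ge10$ such that $xp(\beta)>A$ implies $Z(x,\beta)\le2e^{xp(\beta)}$.*

### Comparing Long and Short Rings

Equation (2) extends $Z$ to complex lengths, which lets us compare the spectra of different rings. Fix $\beta$ and an even $\ell$ with $\ell p(\beta)>A$. Define shifted levels and their partial sums by

$$\varepsilon_i(x)=E_i(x)+\frac{xp(\beta)+\ln2}{\beta},\qquad S_n(x)=\sum_{i<n}\varepsilon_i(x).$$

Set $S_n(x)=\infty$ if the ring has fewer than $n$ levels. By Lemma 2, $\varepsilon_i(x)\ge0$ for $x\ge\ell$. Let $M_n$ be the minimum of $S_n(x)$ over even $x\in[2\ell,5\ell/2]$.

**Lemma 3.** *There is an absolute $c_0\in(0,1]$ such that, for all integers $n\ge1$ and $K\ge3$,*

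$$S_n(K\ell)\ge\frac{c_0}{K}\min\{M_n,\ \ell/\beta\}.$$

Thus the shifted levels cannot fall faster than the inverse length. The shift hides the lowest levels, so we apply the lemma with large $n$.

### Pressure at Low Temperature

**Proposition.** *There are absolute constants $B,B'$ such that, for every integer $K\ge3$,*

$$p(\beta)\le e^{-B'K^2}\quad\Longrightarrow\quad p\big(\beta/(BK)\big)\ge Kp(\beta)/25 .$$

*Proof.* Put $B=8/c_0$ and $p=p(\beta)$. We may assume $p>0$. Let $\ell$ be the least even integer with $\ell p>A$. Put $L=K\ell$ and $u=Lp$, so that $30<u\le2AK$. By Eq. (2) and the monotonicity of the pressure,

$$\sum_ie^{-\beta\varepsilon_i(L)/2}=Z(L,\beta/2)\,e^{-(u+\ln2)/2}\ge e^{u/2}/\sqrt2 .$$

Hence there is an $n\ge e^{u/4}$ with

$$\beta\varepsilon_{n-1}(L)\le4\ln n .$$

Otherwise the sum would be at most $e^{u/4}+\sum_nn^{-2}$, which is too small.

Suppose first that $\ln n>Ku$. The lowest $n$ levels give $Z(L,\beta/8)\ge\sqrt n$. Lemma 2 then gives $Lp(\beta/8)\ge\frac12\ln n-\ln2\ge Ku/3$. So $p(\beta/8)\ge Kp/3$, which implies the claim.

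Suppose instead that $\ln n\le Ku\le2AK^2$. Since $S_n(L)\le4n\ln n/\beta$, Lemma 3 gives

$$\min\{M_n,\ell/\beta\}\le\frac{BK\,n\ln n}{2\beta}.$$

For large enough $B'$, the bound $\ell>Ae^{B'K^2}$ makes $\ell/\beta$ exceed the right side. The inequality therefore holds for $M_n$. Let $x\le5\ell/2$ attain $M_n$, and put $\beta'=\beta/(BK)$. By Jensen's inequality,

$$Z(x,\beta')\ge ne^{-\beta'M_n/n}\ge\sqrt n .$$

Lemma 2 gives $xp(\beta')\ge u/8-\ln2\ge u/10$, and hence $p(\beta')\ge Kp/25$. ∎

For fixed $J$, the pressure tends to zero as $\beta\to\infty$, uniformly in $\Delta$ (see SI). Take $K>25$, and choose $\beta_0$ with $p(\beta_0)\le e^{-B'K^2}$ for all $\Delta$. For $\beta\ge\beta_0$ we can apply the Proposition $\lfloor\ln(\beta/\beta_0)/\ln(BK)\rfloor$ times. This gives

$$p(\beta)\le K(\beta/\beta_0)^{-\alpha},\qquad\alpha=\frac{\ln(K/25)}{\ln(BK)}.\tag{3}$$

One large fixed $K$ yields $p(\beta)\le C_J\beta^{-1/2}$, with $C_J$ depending only on $J$. We may therefore use Eq. (3) again, with $K=\lfloor(\ln\beta)^{1/4}\rfloor$ and $\beta_0=C_J^2e^{2B'K^2}$. The result is

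$$p(\beta)\le\beta^{-1+C/\ln\ln\beta}\tag{4}$$

for all $\Delta$, once $\beta$ exceeds a threshold depending only on $J$.

### The Gap across the Transition

The lowest three levels give $Z(N,\beta)\ge e^{-\beta E_0}(1+2e^{-\beta\Gamma_N})$. Both entries of the maximum in Lemma 1 are at least one, so the maximum is at most their product. Hence

$$1+2e^{-\beta\Gamma_N}\le\tfrac73\,e^{Np(\beta)}.\tag{5}$$

By Eq. (4), the choice $\beta=N^{1+C/\ln\ln N}$, with a suitable $C$, makes $Np(\beta)\le1/10$ for large $N$. Equation (5) then gives $e^{-\beta\Gamma_N}<0.79$, so $\Gamma_N>1/(5\beta)$.

The level $E_1$ always has an eigenvector that is not translation invariant (see Methods). Any translation-invariant excited state therefore has energy at least $E_2$. This proves part (a).

As a consequence, the ground state can be carried across the transition at any length. For any fixed range of tilts and fixed error, a uniform staircase ramp does so in time $N^{3+o(1)}$ (see SI).

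### Conclusions and Outlook

We have shown that the minimum gap of the constrained chain closes with exponent one. No value of the longitudinal field, at any fixed interaction strength, makes it close with a larger exponent. The inverse-length scaling anticipated from six sites in Ref. [1] thus holds for arbitrarily long rings, up to a factor $N^{o(1)}$.

The result concerns the homogeneous spin model with periodic boundaries. It does not cover open ends, lattice disorder, or leakage of the Bose–Hubbard chain into triply occupied sites. The constants are not of experimental size, and the ramp time is not claimed to be optimal. Removing the factor $N^{o(1)}$ and proving that the central charge is $1/2$ are left open.

## Methods

### Mapping onto a Planar Ferromagnet

Take $J$ finite, and undo the energy subtraction for the moment. Divide $\beta$ into $m$ steps of length $\delta$, with $m$ a large multiple of 8. The Trotter approximation $Z_\delta(x,\beta)$ is a sum over variables $n_{j,k}$ on a torus of $x$ columns and $m$ rows. The weights are:

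- $\cosh\delta$ or $\sinh\delta$ for each equal or unequal vertical pair;
- $e^{\delta\Delta n}$ for each site;
- $e^{-\delta Jnn'}$ for each horizontal pair.

In the variables $\sigma_{j,k}=(-1)^j(2n_{j,k}-1)$, this is a nearest-neighbor Ising ferromagnet in a staggered field. It is invariant under time translations and reflections. It is also invariant under $j\to j+1$ and under $j\to1-j$, each combined with $\sigma\to-\sigma$.

We use the standard FKG facts [15]. A ferromagnet in arbitrary fields, and each of its marginals, satisfies the lattice condition

$$\mu(\sigma\vee\sigma')\,\mu(\sigma\wedge\sigma')\ge\mu(\sigma)\,\mu(\sigma').$$

Increasing functions are positively correlated. Raising conditioned spins stochastically raises the others.

The column transfer matrix $T$, in the $n$ variables, is symmetric with positive entries. For even $x$ we have $Z_\delta=\sum_i|\lambda_i|^x$, with largest eigenvalue $\lambda_0=e^{p_\delta(\beta)}$. Replacing one column by an empty one can only increase the horizontal weights, and the diagonal entries of $T^x$ are at most $\lambda_0^x$. Summing over the replaced column gives

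$$e^{xp_\delta}\le Z_\delta(x,\beta)\le2e^{\beta(1+|\Delta|)}e^{xp_\delta}.\tag{6}$$

These bounds are uniform in $\delta$ and $J$. So $p_\delta$ converges as $\delta\to0$, and again as $J\to\infty$, and Eq. (6) holds in both limits. A weak limit of the measures that put weight $|\lambda_i|^4$ at $|\lambda_i|$ gives $\nu_\beta$. Letting $\beta\to\infty$ in Eq. (6) shows that $e_0=\lim E_0(x)/x$ exists and that $E_0(x)\le e_0x$. Subtracting $e_0x$ proves Eq. (2).

Let $\psi_0>0$ be the ground state of the ring. In the same limits, the measure $\psi_0^2$ has positive correlations in $\sigma$, and the map $f\mapsto\psi_0^{-1}e^{-\tau(H-E_0)}\psi_0f$ preserves increasing functions. Increasing functions span all functions, so one of them has a component at level $E_1$. Subtract its mean, evolve it, multiply by $e^{\tau(E_1-E_0)}$ and let $\tau\to\infty$. This yields an eigenvector $\psi_1$ with $\psi_1/\psi_0$ increasing and nonconstant. Translation by one site turns increasing functions into decreasing ones, so $\psi_1$ is not translation invariant.

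### Double Covers of the Torus: Proof of Lemma 1

The torus has three connected double covers. Each corresponds to a nontrivial character $\chi$ that assigns $\pm1$ to winding classes. Their partition functions $Z_\chi$ are $Z_\delta(2x,\beta)$, $Z_\delta(x,2\beta)$ and a twisted one. The twisted one is the trace of a positive operator times a translation of the ring of length $2x$. It is therefore at most $Z_\delta(2x,\beta)$.

A configuration on a cover is a pair $(\sigma,\sigma')$ on the torus, with the two sheets exchanged across a seam. Put $r=(\sigma+\sigma')/2$ and $s=(\sigma-\sigma')/2$. A bond $yy'$ of strength $\kappa$ contributes the exponent $2\kappa(r_yr_{y'}\pm s_ys_{y'})$, with the minus sign on the seam. The fields couple only to $r$.

Given $r$, the signs $s$ therefore form a zero-field Ising model on the sites where $\sigma\ne\sigma'$. In its Fortuin–Kasteleyn expansion, the seam removes exactly those bond configurations that contain an open cycle with $\chi=-1$. Without the seam, $s$ is constant on open clusters. Hence, for two independent configurations,

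$$\frac{Z_\chi}{Z_\delta^2}\ge\Pr\big(\text{no cycle with }\chi=-1\text{ is }+\text{ in one copy and }-\text{ in the other}\big).\tag{7}$$

Cycles here use nearest-neighbor bonds.

Call $\sigma$ *striped* if it has noncontractible cycles of both signs. Disjoint noncontractible simple cycles on a torus share one primitive winding class, up to orientation. In a striped configuration, all noncontractible constant-sign simple cycles therefore share such a class. Exactly one of the three characters equals $+1$ on it.

Let $q_\chi$ be the probability of being striped with character $\chi$, and put $q=\sum_\chi q_\chi$. The event in Eq. (7) occurs if either copy is striped with character $\chi$. It also occurs if neither copy is striped and both lack noncontractible cycles of the same sign. This second case has probability at least $(1-q)^2/2$. Choosing $\chi$ with $q_\chi\ge q/3$ gives

$$\frac{Z_\chi}{Z_\delta^2}\ge1-\Big(1-\frac q3\Big)^2+\frac{(1-q)^2}{2}=\frac12-\frac q3+\frac{7q^2}{18}\ge\frac37 .$$

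In the limit, $\max\{Z(2x,\beta),Z(x,2\beta)\}\ge\frac37Z(x,\beta)^2$. Finally, $Z(2x,\beta)\le e^{xp}Z(x,\beta)$ by Eq. (2), and $Z(x,2\beta)\le e^{-\beta E_0}Z(x,\beta)$. ∎

### Crossing Estimates: Proof of Lemma 2

We show that, for an absolute constant $A$ and even $x\ge8$,

$$Z_\delta(x,\beta)>2\lambda_0^x\quad\Longrightarrow\quad2p_\delta(\beta)-p_\delta(2\beta)\le A/x .\tag{8}$$

This suffices. The combination on the right is unchanged by the energy subtraction, and in the limit it is at least $p(\beta)$. Also, $xp(\beta)>A\ge10$ forces $x\ge8$.

Let $\mu$ be the Gibbs measure on the infinite cylinder of circumference $m$. A $\pm$ *path* is a path of $\pm$ spins with nearest-neighbor or diagonal steps. If a rectangle is not crossed one way by a $+$ path, it is crossed the other way by a $-$ path. Two paths of the same sign that cross each other are joined.

For even $a$, let $P_h(a,b)$ and $P_v(a,b)$ be the probabilities of a horizontal and a vertical $+$ crossing of a rectangle with $a$ columns and $b$ rows. Let $h(a)$ be the probability of a $+$ crossing of $a$ entire columns. By the symmetries above, these probabilities depend on neither position nor sign.

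*Step 1: the hypothesis forces a crossing.* Let $\pi$ be the law of an even column, and write $\pm$ for its constant configurations. Define

$$G(\eta,\eta')=\frac{\mu(\sigma_0=\eta,\ \sigma_x=\eta')}{\pi(\eta)\pi(\eta')}.$$

Then $Z_\delta/\lambda_0^x=\sum_\eta\pi(\eta)G(\eta,\eta)$. The lattice condition gives

$$G(\eta,\eta)\,G(+,-)\le G(+,\eta)\,G(\eta,-).$$

The two factors on the right have mean one under $\pi$. The first increases in $\eta$ and the second decreases, so their product has mean at most one. Thus $Z_\delta/\lambda_0^x\le1/G(+,-)$, and the hypothesis gives $G(+,-)<1/2$.

Choose an even $w\ge x/4$ with $2w<x$. Let $\mathcal W$ be the event that a $+$ path encircles the cylinder within columns $1,\dots,w$ and a $-$ path encircles it within columns $w+1,\dots,2w$.

On $\mathcal W$, condition on the innermost such circuits and on the spins between them. The two outer regions are then independent. By FKG, column $0$ is all $+$ with probability at least $\pi(+)$, and column $x$ is all $-$ with probability at least $\pi(-)$. Hence $\mu(\mathcal W)\le G(+,-)<1/2$. A missing circuit implies a horizontal crossing of the opposite sign, so

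$$h(w)\ge1/4 .$$

*Step 2: gluing across a mirror.* Write sites as $(u,v)$, where $u$ is either the space or the time coordinate. Let $\theta(u,v)=(1-u,v+d)$, with $d=0$ if $u$ is space and $d=1$ if $u$ is time. Then $\theta$ followed by a spin flip preserves $\mu$.

Take rectangles

$$R_1=[1-l,0]\times[1,v_1],\qquad R_2=[1,l]\times[1-2d,v_2],$$

and a height $v_*$. Let $\mathcal E$ be the event that both of the following hold.

1. A $+$ path in $R_1$ runs from $u=1-l$ to $u=0$, first arriving at height $v\le v_*$.
2. A $+$ path in $R_2$ runs from $u=1$, at height $v\ge v_*+3d$, to $u=l$, and is joined within $R_2$ to the bottom side.

We claim that, with probability at least $\mu(\mathcal E)/2$, a $+$ path joins $u=1-l$ to $u=l$. It stays in that strip, at heights between $1-2d$ and $\max(v_1,v_2)+d$.

Let $\gamma_1$ be the lowest $+$ crossing of $R_1$. Let $\gamma_2$ be the outermost $+$ path in $R_2$ from the side $u=1$ to the bottom side. Reveal the spins on or below $\gamma_1$, and those on or outside $\gamma_2$. These spins determine both paths. On $\mathcal E$, they show that $\gamma_1$ ends at height at most $v_*$, that $\gamma_2$ starts at height at least $v_*+3d$, and that $\gamma_2$ is joined to $u=l$.

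Fix such an outcome. Let $\mu_1$ be the conditional measure, and let $\mu_2$ be its image under $\theta$ and the flip. The set $\gamma_1\cup\theta\gamma_1$ is a floor spanning the strip. The set $\gamma_2\cup\theta\gamma_2$ is an arch over the middle of this floor. Let $Q$ be the set of sites above the floor and inside the arch. It contains no revealed site and no image of one, and its boundary lies in the floor and the arch.

Under $\mu_1$ both $\gamma_i$ are $+$, and under $\mu_2$ both $\theta\gamma_i$ are $-$. Every boundary condition on $Q$ under $\mu_1$ therefore dominates every one under $\mu_2$. So $\mu_1$ dominates $\mu_2$ in $Q$.

Now take any spins in $Q$, and color $\gamma_1$ with $+$ and $\theta\gamma_1$ with $-$. Follow the interface that starts above the floor, where its halves meet, until it reaches the arch. Its two sides show that one of two events occurs:

- $\mathcal C_+$: a $+$ path in $Q$ joins $\gamma_1$ to $\gamma_2$;
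- $\mathcal C_-$: a $-$ path in $Q$ joins $\theta\gamma_1$ to $\theta\gamma_2$.

The paths may be empty if the curves touch. Hence $\mu_1(\mathcal C_+)+\mu_2(\mathcal C_-)\ge1$. The second term is the $\mu_1$ probability of a $+$ connection from $\gamma_1$ to $\gamma_2$ in $\theta^{-1}Q$. One of the two terms is at least $1/2$, which proves the claim.

*Step 3: long crossings.* Let $a$ be the largest even number with $a\le w$ and $P_h(a,m/4)\ge1/32$. Such an $a$ exists. Indeed, the step from the first column to the second in any crossing lies in one of eight overlapping slabs of height $m/4$, so $P_h(2,m/4)\ge h(w)/8$.

Let $b\le m/4$ be least with $P_h(a,b)\ge1/32$. Then $P_v(a,b-1)\ge1/2$, where this is read as 1 if $b=1$. A vertical crossing of the lowest $b-1$ rows is joined to every horizontal crossing of the $b$ rows.

Apply Step 2 with $u$ spatial, $l=a$, $v_1=v_2=b$ and $v_*=\lceil b/2\rceil$. Time reflection and FKG give

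$$\mu(\mathcal E)\ge\tfrac14P_h(a,b)^2P_v(a,b-1).$$

Therefore $P_h(2a,b)\ge c$. Overlapping these rectangles, with a vertical crossing in each overlap, gives by FKG

$$P_h(ka,m/4)\ge c^k\qquad(k\ge1).\tag{9}$$

If $a\ge w/16$, Eq. (9) already gives, for every even $L$,

$$h(L)\ge c^{\,1+L/w}.\tag{10}$$

If $a<w/16$, the maximality of $a$ gives $P_v(2a,m/4)\ge1/2$. Apply Step 2 with $u$ temporal, $l=m/4$, $v_1=v_*=2a$ and $v_2=4a+2$. The event $\mathcal E$ is implied by three crossings:

- a vertical crossing of $R_1$;
- a vertical crossing of the last $2a$ columns of $R_2$;
- a horizontal crossing of $R_2$.

By Eq. (9) and FKG, $\mu(\mathcal E)\ge c$. Hence $P_v(8a,m/2)\ge c$.

Place four such vertical crossings around the cylinder, offset by $m/4$, and join them by horizontal crossings of their overlaps. With probability at least $c$, this produces a $+$ circuit within $8a$ columns. Finally, take crossings of width $w$, shifted by between $w/4$ and $w/2$, and join them by such circuits in their overlaps. This proves Eq. (10) in the second case too.

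*Step 4: from crossings to the pressure.* On a torus of even width $L$, require a $+$ crossing of $L-2$ columns, with the remaining two columns all $+$. Since $T$ has positive entries, this has probability at least $\zeta\,h(L-2)$, where $\zeta>0$ does not depend on $L$. Such a configuration has no noncontractible nearest-neighbor cycle of $-$ spins. Equation (7) then gives

$$Z_\delta(L,2\beta)\ge\zeta^2h(L-2)^2Z_\delta(L,\beta)^2 .$$

Take logarithms, divide by $L$ and let $L\to\infty$. Equation (10) and $w\ge x/4$ yield Eq. (8). ∎

### Continuation in the Length: Proof of Lemma 3

Write $p=p(\beta)$. For $\tau\ge\beta$ and complex $z$ with $\operatorname{Re}z\ge\ell$, set

$$\widetilde Z(z,\tau)=2^{-\tau/\beta}e^{-zp\tau/\beta}\int\lambda^{z-4}\,d\nu_\tau(\lambda).$$

At even integers $x$ this equals $\sum_ie^{-\tau\varepsilon_i(x)}$. On the support of $\nu_\tau$ we have $\lambda\le e^{p(\tau)}\le e^{p\tau/\beta}$. Together with Lemma 2, this gives

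$$|\widetilde Z(z,\tau)|\le\widetilde Z(\ell,\tau)\le\widetilde Z(\ell,\beta)^{\tau/\beta}\le1 .$$

Now average over permutations $\varpi$ of $n$ objects:

$$f_\tau(z)=\frac1{n!}\sum_\varpi\operatorname{sgn}(\varpi)\prod_{\text{cycles }\mathfrak c\text{ of }\varpi}\widetilde Z(z,|\mathfrak c|\tau).$$

This function is analytic for $\operatorname{Re}z>\ell$, bounded by one there, and real on the real axis. At even integers it is the trace over antisymmetric $n$-fold states,

$$f_\tau(x)=\sum_{i_1<\dots<i_n}e^{-\tau[\varepsilon_{i_1}(x)+\dots+\varepsilon_{i_n}(x)]}.$$

Since $f_\beta(x)\le1$, it follows that

$$e^{-\tau S_n(x)}\le f_\tau(x)\le e^{-(\tau-\beta)S_n(x)}.\tag{11}$$

The lemma is trivial if $M_n=0$. Otherwise put $k=\lfloor\ell/4\rfloor\ge3$ and $\tau=\beta+k\ln4/M_n$. Then $|f_\tau|\le4^{-k}$ at the $k+1$ nodes $2\ell,2\ell+2,\dots,2\ell+2k$.

Between these nodes, the Lagrange interpolating polynomial is at most $2^k4^{-k}$ in modulus, because the Lebesgue constant for equally spaced nodes is at most $2^k$. Cauchy's estimate on discs of radius $\ell$ bounds the interpolation error by $(2k/\ell)^{k+1}\le2^{-k-1}$. Hence

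$$|f_\tau|\le2^{1-k}\quad\text{on }I=[2\ell,9\ell/4].$$

The harmonic measure of the slit $I$ in the half-plane $\operatorname{Re}z>\ell$, seen from $K\ell$, is at least $c/K$. To see this, put $\xi=z/\ell-1$ and compare with

$$\int_1^{5/4}\ln\Big|\frac{\xi+s}{\xi-s}\Big|\,ds .$$

This function is bounded, is harmonic off the slit, and vanishes on the boundary line. At $\xi=K-1$ it is at least $1/(2K)$.

The two-constants theorem now gives $|f_\tau(K\ell)|\le2^{-c(k-1)/K}$. By the lower bound in Eq. (11),

$$S_n(K\ell)\ge\frac{c\,(k-1)\ln2}{K\,(\beta+k\ln4/M_n)}\ge\frac{c_0}{K}\min\{M_n,\ell/\beta\}.\qquad∎$$

## Supplementary Information

### Uniform Vanishing of the Pressure

Fix $J$ and $\Delta$, and suppose that $p(\beta)\ge p_*>0$ for all $\beta$. Choose an even $x$ with $xp_*>A$. By Lemma 2, $Z(x,\beta)$ stays bounded as $\beta\to\infty$, so $E_0(x)\ge0$. By Eq. (2), $E_0(x)=0$. The ground state is unique, so $Z(x,\beta)\to1$. This contradicts $Z\ge e^{xp_*}$, and therefore $p(\beta)\to0$.

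The pressure is continuous in $\Delta$ and monotone in $\beta$. By Dini's theorem, the convergence is uniform on bounded sets of $\Delta$.

For large $|\Delta|$, let $W=\sum_jw_j$ count the defects of the classical ground state. These are:

- occupied sites, if $\Delta<0$;
- empty sites, if $\Delta>0$ and $J<\infty$;
- pairs of adjacent empty sites, if $\Delta>0$ and $J=\infty$.

The diagonal part of $H_N$ exceeds its minimum $E_{\rm cl}$ by at least $|\Delta|W/2$. Each flip at $j$ creates or destroys the defect $w_j$, so the flip operator is at most $\eta w_j+1/\eta$ for any $\eta>0$. Taking $\eta=|\Delta|/4$ gives

$$H_N\ge E_{\rm cl}+|\Delta|W/4-4N/|\Delta| .\tag{12}$$

We also have $E_0\le E_{\rm cl}$, and each set of defects belongs to at most two configurations. Hence $p(1)\le4/|\Delta|+e^{-|\Delta|/4}$. The convergence is therefore uniform over all real $\Delta$.

### The Gap Does Close: Proof of Part (b)

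Let $J=\infty$ and $g=D\ln N/N$. Suppose that $\Gamma_N\ge g$ for every $\Delta$. We derive a contradiction for a large absolute $D$ and large $N$.

At $\Delta=-N^2$ we have $E_1-E_0\ge N^2-2N$. At $\Delta=N^2$, Eq. (12) and the two Néel trial states give $E_1-E_0\le4/N$. By continuity we can choose $|\Delta|\le N^2$ with $E_1-E_0=g/10$. The level $E_1$ is then simple. By the Methods, $f=\psi_1/\psi_0$ is increasing and odd under translation.

We first show that a local operator connects $\psi_0$ and $\psi_1$. The normalized vector $|\psi_1|$ is translation invariant, and so is orthogonal to $\psi_1$. Its energy is at most $E_1$, because the off-diagonal entries of $H_N$ are nonpositive. Its squared overlap with $\psi_0$ is therefore at least $9/10$. This means $\mathbb E|f|\ge0.9$ under the measure $\psi_0^2$.

Put $\Sigma=\sum_j\sigma_j$. For an increasing event $\mathcal A$, the law conditioned on $\mathcal A$ dominates the law conditioned on its complement. In an ordered coupling the two configurations differ, so

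$$\operatorname{Cov}(1_{\mathcal A},\Sigma)\ge2\Pr(\mathcal A)\Pr(\mathcal A^c).$$

Integrate this over the level sets of $f$. With $f'$ an independent copy, we get $\operatorname{Cov}(f,\Sigma)\ge\mathbb E|f-f'|\ge\mathbb E|f|$. By translation symmetry,

$$|\langle\psi_1|n_0|\psi_0\rangle|\ge1/(3N).$$

Let $P$ project onto $\psi_0$ and $\psi_1$. Let $O$ be the energy of a two-site cell on the far side of the ring from site $0$, so that $H_N$ is the sum of its $N/2$ even translates. Then $POP=(2/N)\operatorname{diag}(E_0,E_1)$, and

$$\|[Pn_0P,POP]\|\ge\frac{g}{15N^2}.\tag{13}$$

We bound the same commutator from above by Gaussian filtering, as in Ref. [16]. Set

$$\tilde n=\int\frac{\sin(g\tau/2)}{\pi\tau}\,e^{-g\tau^2/(2N)}\,e^{iH\tau}n_0e^{-iH\tau}\,d\tau .$$

The Fourier transform of the filter is within $2e^{-0.08gN}$ of 1 at frequencies $|\omega|\le g/10$, and within the same distance of 0 at $|\omega|\ge9g/10$. Hence both $\tilde nP$ and $P\tilde n$ lie within $Ce^{-cgN}$ of $Pn_0P$.

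The Lieb–Robinson bound gives $\|[e^{iH\tau}n_0e^{-iH\tau},O]\|\le C\|O\|e^{-cN}$ for $|\tau|\le cN$. Its constants do not depend on on-site terms [17], and hence not on $\Delta$. The Gaussian factor controls larger $|\tau|$. Since $\|O\|\le2+2N^2$, we obtain

$$\|[Pn_0P,POP]\|\le N^Ce^{-cgN}=N^{C-cD}.$$

For large $D$ this contradicts Eq. (13). ∎

### Duration of a Ramp

We use the random-dwell method of Ref. [18]. Let $\Gamma$ be the lower bound in part (a). Divide a tilt range of length $R$ into $k$ equal steps, with ground states $\phi_i$ and mean pair numbers $\mathcal N_i$. The variational principle at neighboring steps, together with the gap in the translation-invariant sector, gives

$$1-|\langle\phi_i|\phi_{i+1}\rangle|^2\le\frac{R}{k\Gamma}\,(\mathcal N_{i+1}-\mathcal N_i).$$

These losses sum to at most $RN/(k\Gamma)$.

At each step, wait for the sum of $r$ independent times drawn uniformly from $[0,4/\Gamma]$. On average this multiplies every coherence between the ground state and an excited state by at most $2^{-r}$. Starting from the first ground state, the mean final infidelity is therefore at most

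$$\frac{RN}{k\Gamma}+k\,2^{1-r}.$$

For a fixed error, take $k$ of order $N/\Gamma$ and $r$ of order $\ln k$. The total time is then $O(N\Gamma^{-2}\ln N)=N^{3+o(1)}$.
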